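\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\parent}{\operatorname{par}}
\newcommand{\col}{\mathsf{Collision}}
\newcommand{\silence}{\mathsf{Silence}}

\begin{document}

\title{\textbf{Optimal Broadcast in Radio Networks with Collision Detection}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Radio networks model wireless devices whose simultaneous transmissions destroy one another. Their most basic task is broadcast, in which one node delivers a message to all the others. For networks of unknown topology whose nodes can detect collisions, Ghaffari, Haeupler and Khabbazian [PODC 2013] gave a protocol with $O(D+\log^6 n)$ rounds, where $n$ is the size of the network and $D$ is its diameter. The known lower bound is $\Omega(D+\log^2 n)$.

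We close this gap with a randomized protocol that takes $O(D+\log^2 n)$ rounds. More generally, it broadcasts $k$ messages in $O(D+k\log n+\log^2 n)$ rounds, an optimal bound that was previously attained only when all nodes know the topology. The protocol finds collision-free routes by beeping random balanced codewords, which also appear in the work of Ashkenazi, Gelles and Leshem on noisy beeping networks. One codeword of logarithmic length per node suffices for the entire construction.

The routes also tolerate random sender and receiver faults. Over noisy radio networks of known topology we obtain the same optimal bound, which answers a question of Censor-Hillel, Haeupler, Hershkowitz and Zuzic [PODC 2017]. Over noisy networks of unknown topology with collision detection we obtain $O(D+k\log n+\log^3 n)$ rounds.
\end{abstract}

\section{Introduction}

Chlamtac and Kutten~\cite{CK85} introduced radio networks in order to study broadcast among wireless devices that share one frequency. The devices are the nodes of a graph, and in each round each of them either transmits a packet or listens. A listener receives a packet only if exactly one of its neighbors transmits. If two or more do, their packets collide and are lost.

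This work concerns radio networks \emph{with collision detection}, in which a listener can tell a collision from silence. The nodes know a bound $n$ on the size of the network, but they do not know its topology or even their own neighbors. A source holds a message that all nodes must learn. If the diameter is $D$, this requires $\Omega(D+\log^2 n)$ rounds~\cite{ABLP91}. That many rounds suffice when the topology is known~\cite{GPX07,KP07}. For unknown topology, Ghaffari, Haeupler and Khabbazian~\cite{GHK15} achieved $O(D+\log^6 n)$, and to our knowledge their bound has not been improved.

To see the difficulty, suppose that the message advances along many shortest paths at once. A path that is far from the others can forward it at one hop per round. Paths that run side by side jam each other. The usual remedy is the Decay procedure~\cite{BGI92}, in which nodes try the transmission probabilities $1/2,1/4,\ldots,1/n$ in turn, at a cost of $\Theta(\log n)$ rounds per hop. To meet the lower bound we need routes on which all but a few hops are free of collisions. Moreover, the nodes must find these routes over the same colliding channel, in no more time than the broadcast itself may take.

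Two points about the model deserve mention. First, as in~\cite{GHK15}, the nodes share a round counter and may transmit before they hold the message. In our protocol a node other than the source stays quiet until it first senses a transmission. Second, the length of the message matters. A message of $b$ bits can be spelled out in $O(D+b)$ rounds by the mere presence or absence of transmissions~\cite{GH13,CD19}. The $\Omega(\log^2 n)$ bound, and the open problem, concern longer messages, which have to travel inside packets. We determine the complexity for every length $b\ge4\log n$.

\subsection{Results and Techniques}

\subsubsection{Optimal broadcast}

Our main result is that, given collision detection, ignorance of the topology costs only a constant factor in the worst case.

\begin{theorem}[main, informal]\label{thm:main-inf}
In a radio network of unknown topology with collision detection, one message can be broadcast in $O(D+\log^2 n)$ rounds with high probability. Any $k\le n^{O(1)}$ messages can be broadcast in $O(D+k\log n+\log^2 n)$ rounds. For long messages, both bounds are optimal.
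\end{theorem}

The previous bound for $k$ messages was $O(D+k\log n+\log^6 n)$~\cite{GHK15}. Our packets have the size of one message plus $O(\log n)$ bits, and the nodes need not know~$D$. If they know a bound $\Delta$ on the degrees, the running time improves to $O(D+(k+\log n)\log\Delta)$. In Section~\ref{sec:opt} we conclude that broadcasting $k$ messages of $b$ bits has round complexity
\[
\Theta\bigl(D+\min\{kb,\ k\log n+\log^2 n\}\bigr).
\]

\subsubsection{Collision-free routes from a single codeword}

Ashkenazi, Gelles and Leshem~\cite{AGL19} detect collisions in beeping networks as follows. Each active node beeps a random \emph{balanced} codeword of length $\Theta(\log n)$. Different codewords superimpose to a word of excess weight, so a listener only has to count beeps. The same codeword also protects against noise, and hence two tasks that each cost a logarithm are performed for the price of one.

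Our construction of routes has a similar weight test, and also pays for its codeword once. Every node creates a token of rank~$0$, and the tokens climb towards the source in lockstep. A token with no rival of the same rank nearby advances one layer in $O(1)$ rounds, and the edge it crosses becomes a candidate for a collision-free hop. Beeping a whole codeword at every layer would be too slow. Instead, rivals of rank~$j$ beep only the $j$-th pair of bits of their codewords, which is $01$ or $10$. Where the weight test fires, the tokens that sent $01$ disappear. The remaining rivals are promoted to rank $j+1$. In expectation, each rank has at most $3/4$ as many tokens as the previous one, so one codeword lasts for the entire process. The ranks are pipelined, and the length of the codeword is therefore \emph{added} to the number of layers.

\begin{theorem}[routes, informal]
Suppose that each node in $W$ consecutive BFS layers knows its layer and one neighbor in the preceding layer. In $O(W+\log n)$ rounds the nodes can build routes across these layers on which all but $O(\log n)$ hops are free of collisions.
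\end{theorem}

In comparison, the structure used in~\cite{GHK15} takes $O(W\log^4 n)$ rounds to build. One reason for the saving is that an eliminated token never learns who defeated it. It is enough that \emph{some} token of higher rank exists within two hops.

\subsubsection{Noise-resilient broadcast}

In earlier schedules~\cite{GPX07,GHK15} the ranks take turns, so a collision-free edge is served once in $\Theta(\log n)$ rounds. A lost packet then causes a long delay. We separate the ranks in space instead, by smoothing them into a \emph{height} that changes by at most one along each edge. Only local maxima of the height need a collision-free edge, and all such edges can be served every $O(1)$ rounds.

This matters in the noisy radio networks of Censor-Hillel et al.~\cite{CHHZ17}, where transmissions and receptions fail with constant probability. For known topology, they broadcast $k$ messages in $O(D+(k+\log n)\log n\log\log n)$ rounds, and they asked whether $O(D+k\log n+\operatorname{polylog} n)$ is possible.

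\begin{theorem}[noisy broadcast, informal]
In a noisy radio network, $k\le n^{O(1)}$ messages can be broadcast with high probability in $O(D+k\log n+\log^2 n)$ rounds if the topology is known. If the topology is unknown and collision detection is available, $O(D+k\log n+\log^3 n)$ rounds suffice.
\end{theorem}

The first bound is optimal. We do not know whether the term $\log^3 n$ in the second can be reduced to $\log^2 n$. Unlike the noise in~\cite{AGL19}, the faults considered here never turn silence into a signal.

\subsection{Related Work}

Without collision detection, Bar-Yehuda, Goldreich and Itai~\cite{BGI92} broadcast in $O(D\log n+\log^2 n)$ rounds. Czumaj and Rytter~\cite{CR06} and Kowalski and Pelc~\cite{KP05} improved this to $O(D\log(n/D)+\log^2 n)$, which is tight when uninformed nodes must remain silent~\cite{ABLP91,KM98}. Haeupler and Wajc~\cite{HW16} showed that lifting this restriction helps, and Czumaj and Davies~\cite{CD17} obtained $O(D\log n/\log D+\operatorname{polylog} n)$. The energy needed for broadcast was studied by Chang et al.~\cite{CDH18}.

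\medskip

The closest works are those of G\k{a}sieniec, Peleg and Xin~\cite{GPX07} and of Ghaffari, Haeupler and Khabbazian~\cite{GHK15}. Ranks, and the division of hops into fast and slow ones, come from the gathering spanning trees of~\cite{GPX07}. From~\cite{GHK15} we take the outer framework: a wave of collisions that defines the layers, bands of layers that are prepared in parallel, and a pipeline of batches of messages. That paper also schedules slow hops according to a distance-like label and analyzes them backwards in time, as we do. Our contributions are the token process and the height function, which together replace the gathering spanning tree and its schedule.

\medskip

We combine messages by random linear network coding~\cite{HMK06} and use Haeupler's projection analysis~\cite{H11}. Eliminating contenders by random bits is a familiar device in beeping and radio protocols; see, e.g.,~\cite{GH13,BDD25}.

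\section{Preliminaries}

\paragraph{Standard Notations.}
Logarithms are binary, $N(v)$ is the set of neighbors of $v$, and $\F$ is the field with two elements. An event holds \emph{with high probability} if it fails with probability at most $n^{-c}$, where the constant $c$ may be chosen as large as we wish.

\paragraph{The Radio Network Model.}
The network is a connected undirected graph $G$ of diameter~$D$. The nodes know a bound $n$ on their number and a bound $2\le\Delta\le n$ on their degrees. One may always take $\Delta=n$. They have private randomness and a common round counter. We assume distinct identifiers of $O(\log n)$ bits, since random identifiers are distinct with high probability.

In each round a node transmits or listens. A listener gets $\silence$ if no neighbor transmits, the transmitted packet if exactly one does, and $\col$ otherwise. A transmitter gets no feedback. To \emph{beep} is to transmit a dummy packet, and to \emph{hear a beep} is to get anything other than $\silence$. In the model without collision detection, $\silence$ and $\col$ are indistinguishable.

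\paragraph{Noisy Radio Networks.}
Let $\eps\in[0,1)$ be a known constant, on which hidden constants may depend. In every round, every node has a \emph{sender fault} with probability $\eps_s\le\eps$ and a \emph{receiver fault} with probability $\eps_r\le\eps$. All faults are independent. A transmitter with a sender fault emits noise, which its listening neighbors get as $\col$. A listener with a receiver fault gets $\silence$, whatever its neighbors do. Without collision detection this includes both fault models of~\cite{CHHZ17}. The case $\eps=0$ is the noiseless model.

\paragraph{Broadcast Protocols.}
A source $s$ holds $k$ messages from $\F^b$, where $b$ and $k\le n^{O(1)}$ are known. Every node must output all of them. Throughout the paper we set
\[
\lambda=\lceil c_0\log n\rceil,\qquad L=\lceil\log\Delta\rceil+1,\qquad W=\lambda L,
\]
where $c_0$ is a sufficiently large constant. Each bad event below has probability $n^{O(1)}2^{-\Omega(\lambda)}$, so we may take union bounds over polynomially many of them.

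\paragraph{Balanced Codes.}
We use the code $C=\{01,10\}^\lambda$, obtained from the balancing map $0\to01$, $1\to10$ that is also used in~\cite{AGL19}. The pairs of a codeword are numbered $0,\ldots,\lambda-1$. In a uniformly random codeword they are independent and uniform. Each pair has weight~$1$, and the bitwise OR of several pairs has weight~$2$ exactly when they are not all equal.

\paragraph{Two Probabilistic Tools.}
The first is the observation behind Decay~\cite{BGI92}.

\begin{lemma}\label{lem:decay}
For every $1\le d\le\Delta$ there is $q\in\{1,\ldots,L\}$ with the following property. If $d$ nodes transmit independently with probability $2^{-q}$ each, then exactly one transmits with probability at least $1/6$.
\end{lemma}
\begin{proof}
Choose $q$ with $2^{q-1}\le d<2^q$. Then $d2^{-q}(1-2^{-q})^{d-1}\ge 1/(2e)$.
\end{proof}

The second is a tail bound for waiting times of different scales.

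\begin{lemma}\label{lem:wait}
Let $\tau_1,\tau_2,\ldots$ be a finite sequence of nonnegative random variables, revealed one at a time. Suppose that the past determines whether there is an $i$-th term and, if so, a weight $w_i\in[1,w]$ such that $\Pr[\tau_i>xw_i\mid\text{past}]\le(1-p)^x$ for all integers $x\ge0$. Here $0<p\le1$. If $\sum_i w_i\le A$ always holds, then for all $y>0$,
\[
\Pr\Bigl[\sum_i\tau_i>(3A+2yw)/p\Bigr]\le e^{-y}.
\]
\end{lemma}
\begin{proof}
Given the past, $\tau_i/w_i$ is stochastically dominated by $1+Z$, where $Z$ is exponential with rate~$p$. Put $\theta=p/(2w)$. Since $\theta w_i/p\le1/2$,
\[
\E[e^{\theta\tau_i}\mid\text{past}]\le\frac{e^{\theta w_i}}{1-\theta w_i/p}\le e^{3\theta w_i/p}.
\]
The partial products of the factors $\exp(\theta\tau_i-3\theta w_i/p)$ thus form a supermartingale with at most $A$ steps. Hence $\E\exp(\theta\sum_i\tau_i)\le e^{3\theta A/p}$, and Markov's inequality gives the claim.
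\end{proof}

\section{Collision-Free Routes in a Band}\label{sec:routes}

Our protocol cuts the network into pieces of depth $W$. In this section and the next we treat one piece as if it were the whole network. In this section there are no faults.

A \emph{band} is a graph whose nodes are divided into an \emph{inlet} $U$ and a \emph{body} $B$, such that every node of $B$ is within distance $W$ of~$U$. Each node knows which part it belongs to. The \emph{layer} $\ell(v)\in\{1,\ldots,W\}$ of $v\in B$ is its distance from $U$, and $B_\ell$ is the set of nodes of layer~$\ell$. We want to compute the following labels.

\begin{definition}\label{def:label}
A \emph{route labeling} gives each $v\in B$ its layer and a \emph{height} $h(v)\in\{0,\ldots,3\lambda-1\}$, and marks some nodes of $B$ as \emph{repeaters}. Call $v$ a \emph{peak} if $\ell(v)\ge2$ and no neighbor of $v$ in $B$ is higher than $v$. We require:
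\begin{enumerate}
\item[(R1)] The heights of adjacent nodes of $B$ differ by at most one.
\item[(R2)] Every peak $v$ is adjacent to exactly one repeater of layer $\ell(v)-1$, and this repeater has height $h(v)$.
\end{enumerate}
\end{definition}

A peak will receive packets from its repeater without collisions. A node that has a higher neighbor will receive them from such a neighbor by Decay. This is slow, but it can happen fewer than $3\lambda$ times along a route.

The labeling is computed by Algorithm~\ref{alg:setup}. The set $T(\ell,j)\subseteq B_\ell$ consists of the nodes of layer $\ell$ that obtain a token of rank~$j$. Initially $T(\ell,0)=B_\ell$ and the other sets are empty. Nodes join these sets and never leave them. In $\textsc{Match}(\ell,j)$, the nodes of $T(\ell,j)$ are the \emph{contestants} and the nodes of $B_{\ell-1}$ are the \emph{referees}. A node listens whenever it is not told to transmit.

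\begin{algorithm}[ht]
\caption{$\textsc{Setup}$: computing a route labeling of a band}\label{alg:setup}
\small
\begin{enumerate}
\item \textbf{Layers.} In round $1$ the inlet beeps. A node of $B$ that first hears a beep in round $t$ takes layer $t$ and beeps in round $t+1$. This stage stops after $W$ rounds.

\item \textbf{Parents.} Repeat $\lambda$ times: for each $x\in\{0,1,2\}$ and $q\in\{1,\ldots,L\}$, spend one round in which every node of $B$ whose layer is $x$ modulo $3$ transmits its identifier with probability $2^{-q}$. A node $v$ with $\ell(v)\ge2$ takes as $\parent(v)$ the first identifier it receives in a round with $x\equiv\ell(v)-1\pmod 3$.

\item \textbf{Ranks.} Every node of $B$ draws a uniformly random codeword from $C$. Time is divided into steps of six rounds. For $2\le\ell\le W$ and $0\le j<\lambda$, step $W-\ell+3j$ runs $\textsc{Match}(\ell,j)$:
\begin{description}
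\item[Round 1.] All contestants beep.
\item[Round 2.] Every referee that got $\col$ beeps. A contestant that hears a beep is \emph{contested}.
\item[Round 3.] Every uncontested contestant $v$ transmits $\parent(v)$. A referee that receives its own identifier \emph{accepts a token of rank $j$} and joins $T(\ell-1,j)$.
\item[Rounds 4, 5.] Every contested contestant sends pair $j$ of its codeword, beeping on the $1$ and listening on the $0$.
\item[Round 6.] Every referee that heard a beep in both Rounds 4 and 5 beeps. A contested contestant whose pair is $01$ and that hears a beep is \emph{eliminated}. Every other contested contestant is \emph{promoted} and joins $T(\ell,j+1)$.
\end{description}
When all steps are over, $v$ sets $r(v)=\max\{j: v\in T(\ell(v),j)\}$.

\item \textbf{Heights.} Spend one round for each $x=3\lambda-1,\ldots,0$, in this order. A node $v\in B$ that has no height yet takes height $x$, and beeps in round $x$, if $3r(v)=x$ or if it heard a beep in round $x+1$.

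\item \textbf{Repeaters.} A node $u$ is a repeater if it accepted a token of some rank $j$ with $h(u)=3j$.
\end{enumerate}
\end{algorithm}

Two distinct nodes of $T(\ell,j)$ are \emph{rivals} if they have a common neighbor in $B_{\ell-1}$. We first check that the matches behave as intended.

\begin{claim}\label{clm:match}
Suppose that the layers are correct and that every node $v$ with $\ell(v)\ge2$ has a parent in $N(v)\cap B_{\ell(v)-1}$. Then $T(\ell,j)$ is final before $\textsc{Match}(\ell,j)$ starts, and for every contestant $v$ in that match:
\begin{enumerate}
\item $v$ is contested if and only if it has a rival.
\item If $v$ is uncontested, then $\parent(v)$ accepts a token of rank $j$. Tokens are accepted in no other way.
\item $v$ is eliminated if and only if its pair is $01$ and it has a rival whose pair is $10$. Such a rival is promoted.
\end{enumerate}
\end{claim}
\begin{proof}
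Nodes join $T(\ell,j)$ only in $\textsc{Match}(\ell+1,j)$ and $\textsc{Match}(\ell,j-1)$. These run one step and three steps before $\textsc{Match}(\ell,j)$, respectively. If two matches run in the same step, their values of $\ell$ differ by a nonzero multiple of~$3$. A match involves only layers $\ell-1$ and $\ell$, and the layers of adjacent nodes differ by at most one. Hence simultaneous matches do not interfere.

A referee gets $\col$ in Round~1 exactly when it has two or more contestant neighbors, which gives the first item. If $v$ is uncontested, it is the only contestant adjacent to $\parent(v)$, so its packet arrives in Round~3. This gives the second item. A referee beeps in Round~6 exactly when its contested neighbors include both a $01$ and a $10$. Rivals are always contested, and a contested contestant with pair $10$ is always promoted. This gives the third item.
\end{proof}

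Next we show that the codewords are long enough.

\begin{lemma}\label{lem:ranks}
Under the assumptions of Claim~\ref{clm:match}, with probability at least $1-n(3/4)^\lambda$ we have $r(v)<\lambda$ for all $v\in B$.
\end{lemma}
\begin{proof}
Let $P_0=|B|$, and for $j\ge1$ let $P_j$ be the number of promotions to rank~$j$. Fix $j<\lambda$. Let $X_j$ and $Y_j$ be the total numbers of contested and uncontested contestants in the matches of rank~$j$. Each of these contestants is either counted by $P_j$ or accepted a token from an uncontested contestant of rank~$j$. An uncontested contestant passes on only one token. Thus $X_j+Y_j\le P_j+Y_j$, that is, $X_j\le P_j$.

Condition on the parents and on pairs $0,\ldots,j-1$ of all codewords. These determine $P_j$ and all the sets $T(\ell,j)$, because passing a token involves no randomness. They therefore determine who is a rival of whom at rank~$j$. For each contested contestant $v$, fix one rival $v'$. With probability $1/4$, pair $j$ is $01$ at $v$ and $10$ at $v'$, and then $v$ is eliminated. It follows that $\E P_{j+1}\le\frac34\E X_j\le\frac34\E P_j$. Hence $\Pr[P_\lambda\ge1]\le n(3/4)^\lambda$. Finally, a node can reach rank $\lambda$ only by promotion.
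\end{proof}

\begin{theorem}\label{thm:setup}
On any noiseless band, $\textsc{Setup}$ takes $O(W)$ rounds, uses packets of $O(\log n)$ bits, and computes a route labeling with high probability.
\end{theorem}
\begin{proof}
The first four stages take at most $W$, $3W$, $6(W+3\lambda)$ and $3\lambda$ rounds, and the last needs no communication. The first stage is a breadth-first search and is always correct. In the second stage, consider a node $v$ with $\ell(v)\ge2$ and a round with $x\equiv\ell(v)-1$. Then $v$ listens, and among its neighbors only those of layer $\ell(v)-1$ may transmit. By Lemma~\ref{lem:decay}, all parents are found except with probability $n(5/6)^\lambda$. Assume from now on that they are found and that the conclusion of Lemma~\ref{lem:ranks} holds.

\smallskip\noindent\textit{Property (R1).}
Let $\dist_B$ denote distance in the subgraph induced by $B$, and define
\begin{equation}\label{eq:height}
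h(v)=\max_{w\in B}\bigl(3r(w)-\dist_B(v,w)\bigr).
\end{equation}
Then $0\le3r(v)\le h(v)<3\lambda$. Considering the first edge of a shortest path from $v$ to $w$ gives
\begin{equation}\label{eq:rec}
h(v)=\max\Bigl\{3r(v),\ \max_{u\in N(v)\cap B}h(u)-1\Bigr\}.
\end{equation}
By~\eqref{eq:rec} and downward induction on $x$, the nodes that beep in round $x$ of the fourth stage are exactly those with $h(v)=x$. So the algorithm computes the function~\eqref{eq:height}, and (R1) follows from~\eqref{eq:rec}.

\smallskip\noindent\textit{Property (R2).}
Let $v$ be a peak, and write $\ell=\ell(v)$ and $j=r(v)$. Since $v$ has no higher neighbor, \eqref{eq:rec} gives $h(v)=3j$. As $\ell\ge2$ and $j<\lambda$, the node $v$ was a contestant in $\textsc{Match}(\ell,j)$. It was not promoted, by the definition of $r(v)$. Had it been eliminated, a rival $w$ would have been promoted. Their common referee lies in $B$, so $\dist_B(v,w)\le2$, and~\eqref{eq:height} would give $h(v)\ge3(j+1)-2>3j$. Hence $v$ was uncontested.

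It follows that $u=\parent(v)$ accepted a token of rank $j$, so $h(u)\ge3r(u)\ge3j$. Since $v$ is a peak, $h(u)=3j$. Thus $u$ is a repeater of the same height as~$v$.

Suppose that $u'\ne u$ is another repeater in $N(v)\cap B_{\ell-1}$. Its height is a multiple of $3$ and, by (R1), is within one of $3j$. So $h(u')=3j$, and $u'$ accepted a token of rank $j$ from some $v'\in T(\ell,j)$ with $\parent(v')=u'$. Then $v'\ne v$, and $u'$ is adjacent to both. This makes $v'$ a rival of $v$, contrary to $v$ being uncontested.
\end{proof}

\section{Relaying Messages across a Band}\label{sec:relay}

Given a route labeling, we can move a batch of $\lambda$ messages $M_1,\ldots,M_\lambda\in\F^b$ from the inlet to the whole body in $O(W)$ rounds. The procedure tolerates faults and makes no use of collision detection.

A \emph{coded packet} has the form $(\alpha,\sum_i\alpha_iM_i)$ with $\alpha\in\F^\lambda$. Each node $v$ maintains the subspace $Z_v\subseteq\F^\lambda$ of those $\alpha$ for which it can produce the coded packet. For $v\in U$ this is the whole space. For $v\in B$ it is the span of the vectors received so far. Whenever $v$ transmits, it sends the coded packet of a uniformly random $\alpha\in Z_v$. It does so even when $Z_v=\{0\}$, so the pattern of transmissions does not depend on what the nodes know. Once $Z_v=\F^\lambda$, the node knows the batch.

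The schedule is given in Algorithm~\ref{alg:relay}, with $p=(1-\eps)^2/12$ and $F=\lceil25W/p\rceil$. Each frame consists of seven slots of one round each.

\begin{algorithm}[ht]
\caption{$\textsc{Relay}$: moving one batch across a labeled band}\label{alg:relay}
\begin{algorithmic}[1]
\small
\For{frame $f=1,\ldots,F$}
\State $q\gets1+(f\bmod L)$
\State \emph{Fast slots} $x=0,1,2$: every repeater $u$ with $\ell(u)\equiv x\pmod3$ transmits.
\State \emph{Slow slots} $x=0,1,2$: every $u\in B$ with $h(u)\equiv x\pmod3$ transmits with probability $2^{-q}$.
\State \emph{Entry slot}: every $u\in U$ transmits with probability $2^{-q}$.
\EndFor
\end{algorithmic}
\end{algorithm}

For the analysis we assign to each $v\in B$ a nonempty set of \emph{suppliers} and one slot of the frame.
\begin{itemize}
\item If $\ell(v)=1$, its suppliers are its neighbors in $U$, and its slot is the entry slot.
\item If $v$ is a peak, its only supplier is the repeater given by (R2), and its slot is fast slot $(\ell(v)-1)\bmod3$.
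\item Otherwise, its suppliers are its neighbors of height $h(v)+1$, and its slot is slow slot $(h(v)+1)\bmod3$.
\end{itemize}

\begin{claim}\label{clm:chain}
In its own slot, $v$ listens and no neighbor other than a supplier transmits. Moreover, every walk that repeatedly moves from a node of $B$ to one of its suppliers makes at most $3\lambda$ moves from non-peaks and at most $W+3\lambda$ moves from peaks.
\end{claim}
\begin{proof}
Among the neighbors of $v$ in $B$, layers differ from $\ell(v)$ by at most one and heights differ from $h(v)$ by at most one. Both are therefore determined by their residues modulo~$3$. Together with (R2), this gives the first statement.

A move from a peak keeps the height and lowers the layer by one. A move from layer $1$ enters $U$ and ends the walk. Any other move raises the height by one, so there are at most $3\lambda-1$ such moves, and each of them raises the layer by at most one. The layer starts at $W$ or less and stays positive inside $B$. This bounds the number of moves from peaks.
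\end{proof}

\begin{theorem}\label{thm:relay}
Suppose that a band has a route labeling and that all nodes of its inlet know the batch. For any constant $\eps\in[0,1)$, after the $7F=O(W)$ rounds of $\textsc{Relay}$, all nodes of the body know the batch with probability at least $1-ne^{-\lambda}$. Collision detection is not needed.
\end{theorem}
\begin{proof}
Following~\cite{H11}, say that $u$ \emph{knows} a nonzero vector $\mu\in\F^\lambda$ if $\langle\alpha,\mu\rangle=1$ for some $\alpha\in Z_u$. We have $Z_u=\F^\lambda$ if and only if $u$ knows every nonzero $\mu$. Fix $v\in B$ and $\mu\ne0$. We show that $v$ ends up knowing $\mu$ except with probability $e^{-2\lambda}$. A union bound over the at most $n2^\lambda$ choices then proves the theorem.

For every node and every round, draw a fair bit $\xi$ in advance. If a transmitter $u$ knows $\mu$, then each value of $\langle\alpha,\mu\rangle$ is taken on exactly half of $Z_u$. In this case let $u$ choose $\alpha$ uniformly subject to $\langle\alpha,\mu\rangle=\xi$. Otherwise it ignores~$\xi$. This does not change the distribution of the execution.

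Call a frame \emph{good} for a node $w\in B$ if, in the slot of $w$, exactly one supplier $u$ transmits, $u$ has no sender fault, $w$ has no receiver fault, and the bit $\xi$ of $u$ is~$1$. By Claim~\ref{clm:chain}, $w$ then receives the packet of~$u$. So if $u$ knows $\mu$ at the start of that frame, $w$ knows $\mu$ at its end.

Which nodes a frame is good for, and through which suppliers, depends only on the transmission coins, faults and bits $\xi$ of that frame. These are independent across frames. For a peak, every frame is good with probability at least $(1-\eps)^2/2\ge p$. For any other node, any $L$ consecutive frames include one with the value of $q$ given by Lemma~\ref{lem:decay}. That frame is good with probability at least $\frac16\cdot(1-\eps)^2\cdot\frac12=p$.

Now start a walk at $v$ and inspect the frames in the order $F,F-1,\ldots$. When the inspected frame is good for the current node, move to the supplier that transmitted in it. Stop on reaching~$U$. To make sure that the walk ends, extend the sequence of frames by independent imaginary frames $0,-1,\ldots$. If the walk reaches $U$ using only real frames, then $v$ knows $\mu$ at the end. Indeed, every node of $U$ knows $\mu$, and the moves of the walk, read in reverse, carry this knowledge to $v$ in increasing order of frames.

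Let $\tau_i$ be the number of frames inspected at the $i$-th node of the walk. Give it weight $w_i=1$ if that node is a peak and $w_i=L$ otherwise. Frames not yet inspected are independent of the walk so far, so $\Pr[\tau_i>xw_i\mid\text{past}]\le(1-p)^x$ for all integers $x\ge0$. By Claim~\ref{clm:chain},
\[
\sum_i w_i\le(W+3\lambda)+3\lambda L\le7W.
\]
Apply Lemma~\ref{lem:wait} with $A=7W$, $w=L$ and $y=2\lambda$. Except with probability $e^{-2\lambda}$, we get $\sum_i\tau_i\le25W/p\le F$, as required.
\end{proof}

\section{Broadcast over Networks of Unknown Topology}

It remains to cut the network into bands and to pipeline the batches through them. We treat the noiseless and noisy cases together, and then show that the noiseless bound is tight.

\subsection{The Protocol}

Time is divided into \emph{beats} of four rounds, numbered $0$ to $3$. Round $0$ of each beat carries a wave of beeps that starts at the source. The beat $a(v)$ in which the wave reaches $v$ determines its band. We put $a(s)=0$, $V_0=\{s\}$, and
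\[
V_i=\{v:(i-1)W<a(v)\le iW\}\qquad\text{for }i\ge1.
\]
\emph{Band $i$} is the subgraph induced by $V_{i-1}\cup V_i$, with inlet $V_{i-1}$ and body $V_i$. It executes one round of its own protocol per beat, in round $1+(i\bmod3)$.

If $\eps>0$, each round of $\textsc{Setup}$ is repeated $\lambda$ times with the same actions. A listener takes the outcome to be a packet if some repetition delivered one. Failing that, it takes $\col$ if some repetition gave $\col$, and $\silence$ otherwise. Let $S$ be the resulting length of $\textsc{Setup}$. Thus $S=O(W)$ if $\eps=0$, and $S=O(\lambda W)$ if $\eps>0$.

Let $R=7F\ge W$ be the length of $\textsc{Relay}$. For $e\ge1$, \emph{epoch $e$} consists of beats $S+eR+1,\ldots,S+(e+1)R$. The source splits its messages into $K=\lceil k/\lambda\rceil$ batches, padding the last with zeros.

\begin{algorithm}[ht]
\caption{Broadcasting $k$ messages (the three parts run concurrently)}\label{alg:bc}
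\small
\begin{enumerate}
\item \textbf{Wave.} Node $v$ beeps in round $0$ of beats $a(v)+1,\ldots,a(v)+W$. A node that has not been reached yet listens, and sets $a(v)=t$ when it first hears a beep in round $0$ of a beat~$t$.
\item \textbf{Labels.} Band $i$ runs $\textsc{Setup}$ in beats $iW+1,\ldots,iW+S$.
\item \textbf{Messages.} For $g=1,\ldots,K$, band $i$ runs $\textsc{Relay}$ on batch $g$ in epoch $i+g-1$.
\end{enumerate}
\end{algorithm}

A node of $V_i$ knows $i$ by the end of beat $iW$. It takes part only in bands $i$ and $i+1$, which use different rounds, and it halts after epoch $i+K$.

\subsection{Analysis}

\begin{lemma}\label{lem:wave}
With high probability, the wave reaches every node, $|a(u)-a(v)|\le W$ for every edge $(u,v)$, and $\max_v a(v)=O(D+\lambda)$.
\end{lemma}
\begin{proof}
If $\eps=0$ then $a(v)=\dist(s,v)$ and the claim is immediate. In general, call a beat \emph{clear} for $v$ if $v$ has no receiver fault in its round~$0$. Sender faults do not matter here, since noise is heard as a beep. With high probability, every node has a clear beat in every window of $W$ beats among the first $nW$. Assume this holds.

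If $a(u)\le(n-1)W$, then each neighbor $v$ of $u$ is reached no later than its first clear beat after $a(u)$, which is at most $a(u)+W$. By induction on the distance, $a(v)\le W\dist(s,v)\le(n-1)W$ for all~$v$. Hence the preceding statement applies to every edge, in both directions.

Fix a shortest path $s=v_0,\ldots,v_d=v$. Let $t_0=0$, and let $t_i$ be the first beat after $t_{i-1}$ that is clear for~$v_i$. By induction, $a(v_i)\le t_i$ on the event assumed above. Unconditionally, the differences $t_i-t_{i-1}$ are independent geometric variables with success probability at least $1-\eps$. Lemma~\ref{lem:wait} with unit weights gives $t_d\le(3D+2\lambda)/(1-\eps)$ except with probability $e^{-\lambda}$. A union bound over $v$ completes the proof.
\end{proof}

\begin{theorem}\label{thm:main}
In a radio network of unknown topology with collision detection, Algorithm~\ref{alg:bc} broadcasts $k\le n^{O(1)}$ messages of $b$ bits using packets of $b+O(\log n)$ bits. With high probability it succeeds and takes
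\[
O\bigl(D+(k+\log n)\log\Delta\bigr)\ \text{ rounds if }\eps=0,\qquad
O\bigl(D+(k+\log^2 n)\log\Delta\bigr)\ \text{ rounds if }0<\eps<1.
\]
\end{theorem}
\begin{proof}
Condition on an outcome of the wave that satisfies Lemma~\ref{lem:wave}. The coins and faults of all other rounds are independent of it.

By Lemma~\ref{lem:wave}, no edge joins $V_i$ and $V_{i'}$ when $|i-i'|\ge2$. Every $v\in V_i$ with $i\ge1$ heard a beep from a neighbor with a smaller value of $a$, and this neighbor lies in $V_{i-1}\cup V_i$. Since $a$ takes at most $W$ values on $V_i$, following such neighbors leads to $V_{i-1}$ within $W$ steps. So band $i$ is a band in the sense of Section~\ref{sec:routes}.

Bands that use the same round have indices that differ by at least~$3$. The nodes of band $i$ lie in $V_{i-1}\cup V_i$, and those of band $i+3$ lie in $V_{i+2}\cup V_{i+3}$. Such bands are therefore disjoint and no edge joins them. Hence each band runs as if it were the whole network.

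Suppose that $\eps>0$, and consider a listener in one repeated round of $\textsc{Setup}$. If no neighbor transmits, all repetitions give $\silence$. If several transmit, no repetition delivers a packet, and any repetition without a receiver fault gives $\col$. If exactly one transmits, any repetition in which neither side has a fault delivers its packet. In each case the listener obtains the noiseless outcome except with probability at most $(1-(1-\eps)^2)^\lambda$. So for every $\eps\in[0,1)$, Theorem~\ref{thm:setup} and a union bound show that all of the at most $n$ bands with a nonempty body obtain route labelings with high probability.

Band $i$ starts relaying in epoch $i$, after beat $S+iR\ge S+iW$, so its labels are ready. We claim that all nodes of $V_i$ know batch $g$ by the end of epoch $i+g-1$. At the start of that epoch the inlet $V_{i-1}$ knows the batch, either because it is the source or by induction on~$i$. Theorem~\ref{thm:relay} then gives the claim. It is applied at most $nK$ times, so all applications succeed with high probability.

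Let $I=\lceil\max_v a(v)/W\rceil$. All nodes halt by the end of epoch $I+K$. As $R=O(W)$, the number of beats is at most
\[
S+(I+K+1)R=O\Bigl(S+D+\lambda+\frac{kW}{\lambda}+W\Bigr)=O(S+D+kL+W).
\]
Substituting the values of $S$, $L$ and $W$ gives both bounds.
\end{proof}

\subsection{Implications}

Taking $\Delta=n$ in Theorem~\ref{thm:main} gives the upper bounds for unknown topology stated in the introduction. Collision detection is used only by the wave and by $\textsc{Setup}$, and neither is needed when the topology is known.

\begin{corollary}\label{cor:known}
In a noisy radio network of known topology without collision detection, $k\le n^{O(1)}$ messages can be broadcast from a known source with high probability in $O(D+(k+\log n)\log\Delta)$ rounds.
\end{corollary}
\begin{proof}
Define the bands by $a(v)=\dist(s,v)$. By Theorem~\ref{thm:setup}, each band has a route labeling. All nodes select the same one without communicating, for example the lexicographically first. They then run the third part of Algorithm~\ref{alg:bc} with $S=0$, and the proof of Theorem~\ref{thm:main} applies.
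\end{proof}

Table~\ref{tbl} compares these results with earlier protocols whose dependence on $D$ is linear.

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\textbf{Setting}&\textbf{Previous bound}&\textbf{This paper}\\\hline\hline
\rule{0pt}{2.6ex}Unknown topology, one message&$O(D+\log^6n)$ \cite{GHK15}&$O(D+\log^2n)$\\
Unknown topology&$O(D+k\log n+\log^6n)$ \cite{GHK15}&$O(D+k\log n+\log^2n)$\\
Known topology, noisy&$O(D+(k+\log n)\log n\log\log n)$ \cite{CHHZ17}&$O(D+k\log n+\log^2n)$\\
Unknown topology, noisy&none known to us&$O(D+k\log n+\log^3n)$
\end{tabular}
\caption{\small Round complexity of broadcast. The rows with unknown topology assume collision detection. For long messages, the lower bound in every row is $\Omega(D+k\log n+\log^2n)$.}\label{tbl}
\end{table}

\subsection{Optimality}\label{sec:opt}

The lower bounds are due to earlier work. Since collisions can themselves carry information, we spell out how they apply to our model. Say that a set of nodes \emph{serves} a node $y$ if it contains exactly one neighbor of~$y$.

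\begin{lemma}[{\cite{ABLP91}} for (a), {\cite{AGHK14}} for (b)]\label{lem:hard}
There is a constant $c>0$ such that, for every large $n$ and for each of the following two properties, some bipartite graph with sides $X$ and $Y\neq\emptyset$, fewer than $n$ nodes, and no isolated node in $Y$ has that property.
\begin{enumerate}
\item[(a)] For every family of fewer than $c\log^2n$ subsets of $X$, some $y\in Y$ is served by none of them.
\item[(b)] Every subset of $X$ serves at most $|Y|/(c\log n)$ nodes of $Y$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{thm:tight}
Let $4\le D<n$, $b\ge4\log n$ and $k\le n^{O(1)}$. Let packets have at most $\beta b$ bits, for a sufficiently large constant~$\beta$. Over noiseless networks of unknown topology with collision detection, at most $n$ nodes and diameter at most $D$, the round complexity of broadcasting $k$ messages of $b$ bits with high probability is
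\[
\Theta\bigl(D+\min\{kb,\ k\log n+\log^2n\}\bigr).
\]
The lower bound holds even for known topology and success probability $1/2$.
\end{theorem}
\begin{proof}
For the upper bound, use the better of Theorem~\ref{thm:main} and beep waves, which broadcast any string of $kb$ bits in $O(D+kb)$ rounds~\cite{GH13,CD19}.

For the lower bound, consider a protocol with $T$ rounds. A path shows that $T\ge D$. Next, take a graph from Lemma~\ref{lem:hard} and join a new source to all of~$X$. The resulting network has diameter at most~$4$. By averaging, we can fix the coins of all nodes so that the protocol succeeds on at least $2^{kb-1}$ inputs.

Suppose that in every execution some node $y\in Y$ receives at most $z$ packets. The output of $y$ is determined by its identity, by which rounds gave it a packet, a collision or neither, and by the contents of the packets. On a successful input, this output equals the input. Hence $2^{kb-1}\le n\cdot3^T\cdot2^{(\beta b+1)z}$. Since $1+\log n\le kb/2$, we obtain
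\begin{equation}\label{eq:count}
2T+2\beta bz\ge kb/2.
\end{equation}
In the graph with property (a), either $T\ge c\log^2n$ or we may take $z=0$. Thus $T\ge\min\{kb/4,\ c\log^2n\}$. In the graph with property (b), averaging over $Y$ allows $z=T/(c\log n)$. As $b\ge\log n$, inequality~\eqref{eq:count} then gives $T=\Omega(k\log n)$. Together, the three bounds yield
\[
T=\Omega\bigl(D+k\log n+\min\{kb,\log^2n\}\bigr)=\Omega\bigl(D+\min\{kb,\ k\log n+\log^2n\}\bigr).\qedhere
\]
\end{proof}

For $b\ge\log^2n$ the complexity is $\Theta(D+k\log n+\log^2n)$, which completes the proof of Theorem~\ref{thm:main-inf}. The lower bound also holds in noisy networks: fix the faults together with the coins, and note that a node still receives a packet only when it is served. Hence Corollary~\ref{cor:known} is optimal as a function of $n$, $D$ and $k$ as well.

\begin{thebibliography}{99}
\small

\bibitem{ABLP91} N.~Alon, A.~Bar-Noy, N.~Linial and D.~Peleg. A lower bound for radio broadcast. \emph{J. Comput. Syst. Sci.} 43(2), 1991.

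\bibitem{AGHK14} N.~Alon, M.~Ghaffari, B.~Haeupler and M.~Khabbazian. Broadcast throughput in radio networks: routing vs.\ network coding. \emph{SODA}, 2014.

\bibitem{AGL19} Y.~Ashkenazi, R.~Gelles and A.~Leshem. Noisy beeping networks. arXiv preprint, 2019.

\bibitem{BDD25} D.~Banasik, V.~Dani, F.~Dufoulon, A.~Gupta, T.~P.~Hayes and G.~Pandurangan. Energy-efficient maximal independent sets in radio networks. arXiv:2510.08244, 2025.

\bibitem{BGI92} R.~Bar-Yehuda, O.~Goldreich and A.~Itai. On the time-complexity of broadcast in multi-hop radio networks: an exponential gap between determinism and randomization. \emph{J. Comput. Syst. Sci.} 45(1), 1992.

\bibitem{CHHZ17} K.~Censor-Hillel, B.~Haeupler, D.~E.~Hershkowitz and G.~Zuzic. Broadcasting in noisy radio networks. \emph{PODC}, 2017.

\bibitem{CDH18} Y.-J.~Chang, V.~Dani, T.~P.~Hayes, Q.~He, W.~Li and S.~Pettie. The energy complexity of broadcast. \emph{PODC}, 2018. arXiv:1710.01800.

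\bibitem{CK85} I.~Chlamtac and S.~Kutten. On broadcasting in radio networks: problem analysis and protocol design. \emph{IEEE Trans. Commun.} 33(12), 1985.

\bibitem{CD17} A.~Czumaj and P.~Davies. Exploiting spontaneous transmissions for broadcasting and leader election in radio networks. \emph{PODC}, 2017.

\bibitem{CD19} A.~Czumaj and P.~Davies. Communicating with beeps. \emph{J. Parallel Distrib. Comput.} 130, 2019.

\bibitem{CR06} A.~Czumaj and W.~Rytter. Broadcasting algorithms in radio networks with unknown topology. \emph{J. Algorithms} 60(2), 2006.

\bibitem{GPX07} L.~G\k{a}sieniec, D.~Peleg and Q.~Xin. Faster communication in known topology radio networks. \emph{Distrib. Comput.} 19(4), 2007.

\bibitem{GH13} M.~Ghaffari and B.~Haeupler. Near optimal leader election in multi-hop radio networks. \emph{SODA}, 2013.

\bibitem{GHK15} M.~Ghaffari, B.~Haeupler and M.~Khabbazian. Randomized broadcast in radio networks with collision detection. \emph{Distrib. Comput.} 28(6), 2015. Preliminary version in \emph{PODC}, 2013.

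\bibitem{H11} B.~Haeupler. Analyzing network coding gossip made easy. \emph{STOC}, 2011.

\bibitem{HW16} B.~Haeupler and D.~Wajc. A faster distributed radio broadcast primitive. \emph{PODC}, 2016.

\bibitem{HMK06} T.~Ho, M.~M\'edard, R.~Koetter, D.~R.~Karger, M.~Effros, J.~Shi and B.~Leong. A random linear network coding approach to multicast. \emph{IEEE Trans. Inf. Theory} 52(10), 2006.

\bibitem{KP05} D.~R.~Kowalski and A.~Pelc. Broadcasting in undirected ad hoc radio networks. \emph{Distrib. Comput.} 18(1), 2005.

\bibitem{KP07} D.~R.~Kowalski and A.~Pelc. Optimal deterministic broadcasting in known topology radio networks. \emph{Distrib. Comput.} 19(3), 2007.

\bibitem{KM98} E.~Kushilevitz and Y.~Mansour. An $\Omega(D\log(N/D))$ lower bound for broadcast in radio networks. \emph{SIAM J. Comput.} 27(3), 1998.

\end{thebibliography}

\end{document}
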